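\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\HP}{{\mathbb{H}}}
\newcommand{\W}{{\mathcal{W}}}
\newcommand{\CC}{{\mathcal{C}}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Zero-dispersion and hydrodynamic limits of ILW]{The zero-dispersion and hydrodynamic limits\\of the intermediate long wave equation}
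\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the intermediate long wave equation has a weak zero-dispersion limit for all times and all initial data in $L^2$, on the line and on the circle, and we identify this limit through an obstacle problem in the spectral plane. More generally, for any $L^2$-bounded family of solutions, we show that the macroscopic density of states at time zero determines that at all other times, and that it obeys the kinetic equation of soliton gases. The proofs rest on a large-data Weyl theory for the nonlocal Lax operator, which includes a Wronskian and a $2\times2$ transfer matrix.
\end{abstract}

\maketitle

\section{Introduction}

Long waves on the interface between two fluid layers of finite depth are modeled by the intermediate long wave equation,
\begin{equation}\tag{ILW}\label{ILW}
\tfrac{d}{dt}q=-Tq''-\tfrac1hq'-2qq', \qtq{where} \widehat{Tf}(\xi)=i\coth(h\xi)\widehat f(\xi).
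\end{equation}
Here $q$ is real-valued and $h>0$ is the depth. The scaling $q\mapsto cq(c^2t,cx)$ changes $h$ to $h/c$, so we fix $h=\frac12$ throughout.

This paper concerns waves of unit amplitude that fill a region of length $1/\eps$ and are observed for times of order $1/\eps$. The function $u(t,x)=q(t/\eps,x/\eps)$ then solves
\begin{equation}\tag{ILW$_\eps$}\label{ILWe}
\tfrac{d}{dt}u=-\eps T_\eps u''-2u'-2uu', \qtq{where} \widehat{T_\eps f}(\xi)=i\coth(\tfrac{\eps\xi}2)\widehat f(\xi).
\end{equation}
We pose this equation on $\mathcal M=\R$ or $\mathcal M=\T=\R/\Z$, regarding functions on $\T$ as periodic functions on $\R$. In both geometries, $H^\infty$ data yield global smooth solutions \cite{ABFS}. Moreover, the equation is globally well-posed in $L^2$ and conserves the $L^2$ norm \cite{CLOP,IS}. For results below $L^2$, see \cite{GL,HGKV}.

As $\eps\to0$, the equation \eqref{ILWe} formally becomes the inviscid Burgers equation. Once the solution of the latter breaks, one expects oscillations of wavelength $\eps$ and can hope only for a weak limit. The zero-dispersion problem is to decide whether this limit exists and to determine it.

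For the Korteweg--de Vries equation, Lax and Levermore \cite{LL} solved this problem for single-bump data, after replacing the scattering data by their WKB approximation; see also \cite{DVZ,V}. For the Benjamin--Ono equation, bell-shaped data were treated in \cite{Gassot,MX}. G\'erard \cite{Gerard} then used his explicit formula to obtain the limit for all data in $L^2\cap L^\infty(\R)$; for the circle, see \cite{Maehlen}.

Much less is known about \eqref{ILW}. Perry and Wu \cite{PW} have justified the direct part of the inverse scattering scheme of \cite{KAS}, mostly for small data, and they leave the inverse problem open. In our setting, $q$ has $L^2$ norm of order $\eps^{-1/2}$. The work closest to ours is that of Mitchell \cite{Mitchell}. Given a positive single-bump function $u_0$, he uses a formal WKB analysis to select a family of multisolitons. He finds their distributional limit in terms of an equilibrium measure and proves that they converge in $L^2$ to the Burgers solution from time zero until the breaking time. His results do not address the solutions with initial data $u_0$.

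Our first theorem solves the zero-dispersion problem for every $u_0\in L^2(\mathcal M)$. To state it, let
\[
\HP=\{\lambda\in\C:\Im\lambda<\pi\},\qquad \HP^\circ=\HP\setminus\R,\qquad a(\xi)=\xi+e^{-\xi}-1.
\]
The function $a$ maps the strip $0<\Im\xi<\pi$ conformally onto $\HP\setminus[0,\infty)$; we denote its inverse by $\zeta(\lambda)$. We write $\CC$ for the class of real harmonic functions $w$ on $\HP^\circ$ for which both $w_+=\max\{w,0\}$ and $w_-=\max\{-w,0\}$ extend to subharmonic functions on $\HP$.

\begin{definition}[The obstacle problem]\label{D:obs}
A \emph{profile} is a family $\Psi(y)$, $y\in\R$, of real functions on $\HP^\circ$ such that $\Psi(0)=0$, $0\le\Psi(y')-\Psi(y)\le\pi(y'-y)$ for $y<y'$, and $\Psi(y)\to\pm\infty$ pointwise as $y\to\pm\infty$. A function $\Phi$ on $\HP^\circ$ \emph{solves the obstacle problem for $\Psi$ at $(t,x)$} if
\begin{enumerate}
\item[(i)] $\Phi-\Psi(y)\in\CC$ for every $y\in\R$;
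\item[(ii)] $|\Phi(\lambda)-\pi(x+2t\Re\lambda)|\le C\langle\lambda\rangle\sqrt{\pi-\Im\lambda}$ for some $C$;
\item[(iii)] $\Phi(-i\kappa)=2t\kappa\log\kappa+o(\kappa)$ as $\kappa\to\infty$.
\end{enumerate}
\end{definition}

Here and below, $\eps$ tends to zero along an arbitrary sequence.

\begin{theorem}\label{T1}
Let $u^\eps$ be solutions to \eqref{ILWe} with $u^\eps(0)\to u_0$ in $L^2(\mathcal M)$, and set
\begin{equation}\label{WKB}
\Psi(y;\lambda)=\int_0^y\Im\zeta\bigl(\lambda+u_0(x)\bigr)\,dx.
\end{equation}
Then $\Psi$ is a profile and its obstacle problem has a unique solution $\Phi(t,x;\lambda)$ at every $(t,x)\in\R^2$. The functions $u^\eps(t)$ converge weakly in $L^2(\mathcal M)$, uniformly on compact time intervals, and their limit $\bar u(t)$ is given by
\begin{equation}\label{recover}
\int_x^{x'}\!\bar u(t,y)\,dy=\lim_{\kappa\to\infty}\kappa\bigl[(x'-x)\Im\zeta(-i\kappa)-\Phi(t,x';-i\kappa)+\Phi(t,x;-i\kappa)\bigr].
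\end{equation}
\end{theorem}

This applies both to $u^\eps(0)=u_0$ and to the multisolitons of \cite{Mitchell}. Thus, for the data considered there, Mitchell's variational formula gives the limit of the true Cauchy problem.

Our second theorem allows the data themselves to oscillate on the scale $\eps$ in an arbitrary way. One example is a soliton gas: $O(1/\eps)$ solitons of bounded amplitude, placed anywhere. Zakharov \cite{Zakharov} and El \cite{El} proposed that such states are governed by a kinetic equation for the local density of states of the Lax operator. The same principle underlies generalized hydrodynamics \cite{BCDF,CDY}. Aggarwal and Nicoletti \cite{AN} recently proved a limit of this kind for the Toda lattice with random data; we know of none for \eqref{ILW}.

We use the Lax operator in the form employed by Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HGKV}, always acting on $L^2(\R)$:
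\begin{equation}\label{L}
L=a(D)-q=D+e^{-D}-1-q,\qquad D=-i\partial_x.
\end{equation}
Functions in its domain are holomorphic in the strip $0<\Im z<1$. Let $e_x$ denote evaluation at the point $z_x=x+\frac i2$. The \emph{local density of states} is the measure $\mu_x(dE;q)$ defined by
\[
\int F\,d\mu_x=\langle e_x,F(L)e_x\rangle.
\]
We will see that each eigenvalue of $L$, that is, each soliton, contributes unit mass to $\mu_x(dE)\,dx$. To a solution $u^\eps(t,x)=q^\eps(t/\eps,x/\eps)$ we associate the measures
\[
\nu^\eps_t=\mu_{x/\eps}\bigl(dE;q^\eps(t/\eps)\bigr)\,dx \quad\text{on $\R^2$}.
\]
By Lemma~\ref{L:DOS}, these are vaguely precompact and all limit points have the form $\rho(x;dE)\,dx$. Lastly, for a measure $\rho$ on $\R$, we define
\begin{equation}\label{Gamma}
\Gamma[\rho](\lambda)=\pi-\int G(\lambda,E)\,\rho(dE), \qtq{where} G(\lambda,E)=\log\Bigl|\frac{\lambda-E-2\pi i}{\lambda-E}\Bigr|
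\end{equation}
is the Green's function of $\HP$.

\begin{theorem}\label{T2}
Let $u^\eps$ be solutions to \eqref{ILWe} with $u^\eps(0)$ bounded in $L^2(\mathcal M)$, and suppose that $\nu^\eps_0\to\rho(0,x;dE)\,dx$ vaguely.

\textup{(a)} The conclusions of Theorem~\ref{T1} hold with $\Psi(y)=\int_0^y\Gamma[\rho(0,x)]\,dx$. Moreover, for every $t\in\R$, the measures $\nu_t^\eps$ converge vaguely to the measure $\rho(t,x;dE)\,dx$ determined by $\partial_x\Phi(t,x)=\Gamma[\rho(t,x)]$.

\textup{(b)} In the sense of distributions,
\begin{equation}\label{kinetic}
\partial_t\rho+\partial_x(v\rho)=0.
\end{equation}
For almost every $(t,x)$, the velocity $v(t,x;\cdot)$ is determined by $\rho=\rho(t,x;dE)$ alone, as follows. The obstacle problem for the linear profile $y\mapsto y\Gamma[\rho]$ at the point $(1,0)$ has a unique solution, which we denote by $-J$, and
\begin{equation}\label{EOS}
\Delta J=2\pi v\rho \quad\text{on $\HP$},\qquad J=v\,\Gamma[\rho]\quad\text{$\rho$-almost everywhere}.
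\end{equation}
\end{theorem}

No randomness, diluteness, or regularity of the limit is assumed, and radiation is treated together with solitons. Formally inverting the Laplacian turns \eqref{EOS} into the usual equation of state,
\[
v(E)=-2E+\tfrac1\pi\int G(E,E')\bigl[v(E)-v(E')\bigr]\rho(dE').
\]
This integral diverges logarithmically even when $q\equiv0$; condition (iii) supplies the renormalization.

To interpret condition (i), note that $N=\frac1{2\pi}\Delta\Phi$ is a measure on the real axis with $\partial_xN=\rho$. By Lemma~\ref{L:Kato}, (i) implies that
\[
\bigl[\Phi(t,x)-\Phi(0,y)\bigr]\bigl[N(t,x)-N(0,y)\bigr]\ge0 \quad\text{for all $y$}.
\]
Thus, at each energy, the pair $(\Phi,N)$ remains on the monotone curve traced out by the initial data. This is akin to the geometric solution of generalized hydrodynamics in \cite{DSY}. For a single positive bump and a negative energy, the curve has one step, and its three pieces correspond to the three alternatives in the variational conditions of \cite{LL}.

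The main difficulty is that $L$ is nonlocal and $L\psi=\lambda\psi$ has infinitely many independent solutions. As Killip, Vi\c{s}an, and Wu \cite{KVW} point out, the usual Wronskian and the factorization of the Green's function are lost. Our starting point is the identity
\begin{equation}\label{conj}
e^{\pm\pi x}Le^{\mp\pi x}=\widetilde L\pm i\pi, \qtq{where} \widetilde L=D-e^{-D}-1-q \quad\text{is self-adjoint}.
\end{equation}
It yields a Combes--Thomas estimate \cite{CT} that is independent of $q$. We deduce in Theorem~\ref{T:Weyl} that for $|\Im\lambda|<\pi$, the solutions growing more slowly than $e^{\pi|x|}$ form a space of dimension exactly two, however large the potential. This space carries a Wronskian and a transfer matrix that is holomorphic across the spectrum. Two precursors should be mentioned: a rank-one identity for the free resolvent conjugated by $e^{2\pi x}$ is central to \cite{KVW}, and rank-one commutators involving $\tanh$ appear in \cite{Kato}.

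The function $\Phi$ is the limiting exponential decay rate of the Weyl solution in space-time, as in the modulation theory of \cite{FFM}. Condition (i) reflects the subharmonicity of the logarithm of the norm of the transfer matrix. This principle, like the Thouless formula of which \eqref{Gamma} is an analogue, comes from the theory of ergodic Schr\"odinger operators \cite{CS,Thouless}. Our uniqueness proof uses the functions $\Psi(y)$ much as Kru\v{z}kov \cite{Kruzhkov} uses constants. These arguments give no rate of convergence and do not describe the individual oscillations.

\section{Notation and Preliminaries}\label{S:2}

We write $A\lesssim B$ when $A\le CB$. In Sections~\ref{S:2}--\ref{S:4} all such constants are absolute; in particular, they do not depend on $q$. Inner products are linear in the second entry. Throughout,
\[
\eta=\Im\lambda \qtq{and} \Pi=\{\lambda\in\C:|\eta|<\pi\}.
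\]

The mapping property of $a$ stated above is classical. Indeed, $\Im a'>0$ on the convex strip $0<\Im\xi<\pi$, so a value taken there is taken nowhere else in the closed strip. Moreover, $\Im a<\pi$ in the strip, $a\to\infty$ at both its ends, and its edges are mapped onto $[0,\infty)$ and $\R+i\pi$.

Unless stated otherwise, $q$ is real and is bounded together with all its derivatives. For $x\in\R$, we define
\begin{gather*}
s_x(z)=\sech\pi(z-x),\qquad p_x(z)=\tanh\pi(z-x),\qquad \|f\|_x=\|s_xf\|_{L^2(\R)},\\
K(x)=\bigl\|e^{-|\cdot-x|}q\bigr\|_{L^2(\R)},\qquad \Lambda(x)=\langle\lambda\rangle+K(x).
\end{gather*}

Let $X_0$ be the space of $\psi\in H^\infty(\R)$ with $e^{-D}\psi\in H^\infty(\R)$. Such functions are holomorphic in the strip $0<\Im z<1$, are smooth on its closure, and tend to zero uniformly at its ends. For $\theta\in\R$, let
\[
X_\theta=e^{-\theta z}X_0 \qtq{and} Y_\theta=e^{-\theta x}H^\infty(\R).
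\]
On sums of the spaces $X_\theta$, we interpret $e^{-D}$ as the shift $S\psi(x)=\psi(x+i)$. Splitting with the entire function $\pi^{-1/2}\int_{-\infty}^ze^{-y^2}dy$ shows that $X_0\subset X_\pi+X_{-\pi}$. We also write $\phi^*(z)=\overline{\phi(\bar z+i)}$ for the reflection in the midline of the strip.

\begin{lemma}\label{L:R}
Let $\theta\in\{0,\pm\pi\}$ and $\eta\ne\theta$. Then $L-\lambda:X_\theta\to Y_\theta$ is invertible. Its inverse $R_\theta(\lambda)$ is holomorphic in $\lambda$ and smooth in $q$, has formal adjoint $R_{-\theta}(\bar\lambda)$, and satisfies
\begin{equation}\label{R bound}
\|e^{\theta x}R_\theta(\lambda)e^{-\theta x}\|_{L^2\to L^2}\le|\eta-\theta|^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $e^{\theta x}Le^{-\theta x}=a(D+i\theta)-q$, which gives \eqref{conj}. Both $L$ and $\widetilde L$ are self-adjoint on
\[
\mathcal D=\{\psi:(\langle\xi\rangle+e^{-\xi})\widehat\psi\in L^2\}.
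\]
This proves invertibility from $\mathcal D$ to $L^2$, the bound \eqref{R bound}, and the formula for the adjoint. As multiplication by $q$ preserves $H^k$, induction shows that the conjugated operator is an isomorphism from $\langle D\rangle^{-k}\mathcal D$ to $H^k$ for each $k\geq 0$. The remaining claims follow.
\end{proof}

Our substitute for the Wronskian is the sesquilinear form
\begin{equation}\label{W}
\W_x(\phi,\psi)=\pi\int_\R s_x^2\,\bar\phi\,\psi\,dy-2\,\overline{\phi(z_x)}\,\psi(z_x).
\end{equation}

\begin{lemma}[Green's formula]\label{L:Green}
Let $\phi\in X_\alpha$ and $\psi\in X_\beta$. Suppose that either $w=p_x+1$ and $0\le\alpha+\beta\le2\pi$, or $w=p_x-1$ and $-2\pi\le\alpha+\beta\le0$. Then for all $\lambda\in\C$,
\begin{equation}\label{Green}
\int_\R w\,\bigl[\bar\phi\,(L-\lambda)\psi-\overline{(L-\bar\lambda)\phi}\;\psi\bigr]\,dy=i\W_x(\phi,\psi).
\end{equation}
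\end{lemma}

\begin{proof}
The function $w$ has period $i$. Its only pole in the strip is at $z_x$, with residue $1/\pi$. For $F=\phi^*\psi$, the product $wF$ is integrable on the edges of the strip and vanishes at its ends. Hence
\begin{equation}\label{residue}
\int_\R w(y)\bigl[F(y+i)-F(y)\bigr]\,dy=-2iF(z_x).
\end{equation}
As $F(y+i)-F(y)=\bar\phi\,S\psi-\overline{S\phi}\,\psi$, this is the contribution of $e^{-D}$ to \eqref{Green}. That of $D$ is $-i\int w(\bar\phi\psi)'=i\pi\int s_x^2\bar\phi\psi$. The other terms cancel.
\end{proof}

We now turn to the local density of states, allowing $q$ to be merely uniformly locally square integrable. Since
$\|q\psi\|_{L^2}^2\lesssim\sup_xK(x)^2\,\|\psi\|_{L^2}\|\psi\|_{H^1}$,
the operators $L$ and $\widetilde L$ remain self-adjoint on $\mathcal D$. The functional $e_x$ has Fourier transform $(2\pi)^{-1/2}e^{-i\xi x-\xi/2}$ and so belongs to the dual space $\mathcal D^*$. Thus $(1+E^2)^{-1}\mu_x(dE)$ is the spectral measure of the vector $(L+i)^{-1}e_x\in L^2$. By the resolvent identity, $\mu_x$ is a vaguely continuous function of $q$ in the uniformly local $L^2$ norm. We define $\widetilde\mu_x$ in the same way, using $\widetilde L$.

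\begin{lemma}\label{L:DOS}
Uniformly for such $q$ and for $x,E_0\in\R$,
\[
\int\frac{d\mu_x(E)+d\widetilde\mu_x(E)}{1+(E-E_0)^2}\lesssim1.
\]
\end{lemma}

\begin{proof}
The potential cancels from \eqref{Green}, which extends to $\phi=\psi\in\mathcal D$ by density. Averaging the two choices of $w$ gives
\begin{equation}\label{virial}
\bigl|\pi\|\psi\|_x^2-2|\psi(z_x)|^2\bigr|\le2\|\psi\|_{L^2}\|(L-E_0)\psi\|_{L^2}.
\end{equation}
Hence $|\psi(z_x)|\lesssim\|(L-E_0-i)\psi\|_{L^2}$, which is the claim for $\mu_x$. For $\widetilde L$, only the sign of the term $|\psi(z_x)|^2$ changes.
\end{proof}

For an eigenfunction $\psi$, integrating \eqref{virial} yields $\int|\psi(z_x)|^2\,dx=\|\psi\|_{L^2}^2$. This is the normalization mentioned in the introduction.

We will use the following standard facts from potential theory; see \cite{AG,Ransford}. A locally integrable function $w$ with $\Delta w\ge0$ agrees almost everywhere with a unique subharmonic function, which is the pointwise limit of its radial mollifications. We identify the two. If $w$ is also locally bounded, then $w\in H^1_\loc$ by Caccioppoli's inequality. If $A(\lambda)$ is a holomorphic family of bounded operators, then $\log\|A(\lambda)\|$ is subharmonic.

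It follows that each $w\in\CC$ lies in $H^1_\loc\cap L^\infty_\loc(\HP)$, that its mollifications converge at every point (this defines $w$ on $\R$), and that $\Delta w$ is a signed Radon measure carried by $\R$. The class $\CC$ is closed under multiplication by real numbers and under limits in $L^1_\loc(\HP)$.

\section{Weyl solutions and the transfer matrix}\label{S:3}

We first show that a solution is controlled on the midline by its local $L^2$ norm.

\begin{lemma}\label{L:mid}
If $\psi\in X_\pi+X_{-\pi}$ and $L\psi=\lambda\psi$, then
\[
|\psi(z_x)|+|\psi'(z_x)|\lesssim\Lambda(x)\|\psi\|_x.
\]
\end{lemma}

\begin{proof}
Take $x=0$ and let $c(z)=e^{-z^2}/z$. For $|z-\frac i2|\le\frac14$, Cauchy's formula gives
\[
2\pi i\,\psi(z)=\int_\R\bigl[\psi(y)c(y-z)-S\psi(y)\,c(y+i-z)\bigr]\,dy.
\]
We substitute
\begin{equation}\label{S psi}
S\psi=(\lambda+1+q)\psi+i\psi'
\end{equation}
and integrate the last term by parts. This yields
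\[
|\psi(z)|\lesssim\int e^{-y^2/2}\bigl(\langle\lambda\rangle+|q|\bigr)|\psi|\,dy\lesssim\Lambda(0)\|\psi\|_0.
\]
The bound on $\psi'$ follows from Cauchy's estimate.
\end{proof}

We consider three differences of resolvents and three spaces of solutions:
\begin{alignat*}{3}
Z_+&=R_\pi-R_0,&\qquad V_+&=\{\psi\in X_\pi+X_0:L\psi=\lambda\psi\},&\qquad&\lambda\in\HP^\circ,\\
Z_-&=R_0-R_{-\pi},& V_-&=\{\psi\in X_0+X_{-\pi}:L\psi=\lambda\psi\},&&\bar\lambda\in\HP^\circ,\\
Z&=R_\pi-R_{-\pi},& V&=\{\psi\in X_\pi+X_{-\pi}:L\psi=\lambda\psi\},&&\lambda\in\Pi.
\end{alignat*}
We write $Z_\bullet=R_\theta-R_{\theta'}$ and $V_\bullet$ for any one of these. The elements of $V_\pm$ are the Weyl solutions; they are square integrable at $\pm\infty$. For $\lambda\in\Pi\setminus\R$, we have $Z=Z_++Z_-$ and $V_\pm\subset V$. It is essential that $Z$ and $V$ are also defined for real $\lambda$.

\begin{theorem}\label{T:Weyl}
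We have $\dim V_\pm=1$, $\dim V=2$, and $V_\bullet=Z_\bullet C_c^\infty(\R)$. The operator $s_xZ_\bullet s_x$ is bounded on $L^2$, has range $s_xV_\bullet$, and its nonzero singular values $\sigma$ satisfy
\begin{equation}\label{sing}
\Lambda(x)^{-2}\lesssim\sigma\lesssim|\eta-\theta|^{-1}+|\eta-\theta'|^{-1}.
\end{equation}
If $\psi\in V_+(\lambda)$ and $\phi\in V_-(\bar\lambda)$ are nonzero, then $\W=\W_x(\phi,\psi)$ is nonzero and independent of $x$, and
\begin{equation}\label{rank one}
Z_+f=\frac{2\langle\phi,f\rangle}{i\W}\,\psi, \qtq{so that} \|s_xZ_+s_x\|=\frac{2\|\phi\|_x\|\psi\|_x}{|\W|}.
\end{equation}
\end{theorem}

\begin{proof}
Let $A=s_xZ_\bullet s_x$. As $s_x(y)\le2e^{-\pi|y-x|}$, the upper bound in \eqref{sing} follows from \eqref{R bound}. By the resolvent identity, $A$ is norm-continuous in $\lambda$ and in $q\in L^\infty$.

Let $f,g\in C_c^\infty$ and $\psi=Z_\bullet f\in V_\bullet$. Using Lemma~\ref{L:Green} with $w=p_x-1$ and $w=p_x+1$, respectively, we find that
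\[
i\W_x\bigl(R_{-\theta}(\bar\lambda)g,\psi\bigr)=-\!\int(p_x-1)\bar g\psi,\qquad
i\W_x\bigl(R_{-\theta'}(\bar\lambda)g,\psi\bigr)=-\!\int(p_x+1)\bar g\psi.
\]
Subtracting gives
\begin{equation}\label{reproduce}
i\W_x(Z_\bullet^*g,Z_\bullet f)=2\langle g,Z_\bullet f\rangle.
\end{equation}
Both arguments of $\W_x$ satisfy the hypotheses of Lemma~\ref{L:mid}, the first with $\bar\lambda$ in place of $\lambda$. Replacing $f,g$ by $s_xf,s_xg$ and using density, we deduce that
\[
|\langle g,Af\rangle|\lesssim\Lambda(x)^2\|A^*g\|_{L^2}\|Af\|_{L^2}\quad\text{for all $f,g\in L^2$}.
\]
The choice $g=Af$ gives $\|Af\|_{L^2}\lesssim\Lambda(x)^2\|A^*Af\|_{L^2}$. Thus the spectrum of $|A|$ does not meet an interval $(0,c\Lambda(x)^{-2})$. This is the lower bound in \eqref{sing}.

Because of this gap, the projection onto $(\ker A)^\perp$ is norm-continuous in $(\lambda,q)$. The rank of $A$ is therefore locally constant. Deforming $q$ linearly to zero, it suffices to compute it for $q\equiv0$. In that case,
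\[
R_\theta f(y)=\frac1{\sqrt{2\pi}}\int_{\R+i\theta}\frac{e^{i\xi y}\widehat f(\xi)}{a(\xi)-\lambda}\,d\xi
\qtq{and so} Z_+f(y)=-i\sqrt{2\pi}\,\frac{\widehat f(\zeta)}{a'(\zeta)}\,e^{i\zeta y},
\]
where $\zeta=\zeta(\lambda)$. The same formula holds for $Z_-$, with $\zeta$ replaced by $\overline{\zeta(\bar\lambda)}$. Thus $Z_\pm$ have rank one. Moreover, $Z$ has rank two for $\lambda\in\Pi\setminus\R$ and hence, by local constancy, for all $\lambda\in\Pi$.

Next, write a given $\psi\in V_\bullet$ as $\psi_1-\psi_2$ with $\psi_1\in X_\theta$ and $\psi_2\in X_{\theta'}$. Then $f=(L-\lambda)\psi_1=(L-\lambda)\psi_2$ lies in $Y_\theta\cap Y_{\theta'}$ and $\psi=Z_\bullet f$. Approximating $f$ by test functions shows that $\psi$ lies in the $L^2_\loc$ closure of the finite-dimensional space $Z_\bullet C_c^\infty$. Hence $V_\bullet=Z_\bullet C_c^\infty$.

Lastly, $Z_+(\lambda)^*=-Z_-(\bar\lambda)$, so $Z_+f=c\langle\phi,f\rangle\psi$ for some $c\ne0$. Inserting this into \eqref{reproduce} gives $ic\W_x(\phi,\psi)=2$ for every $x$.
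\end{proof}

Now let $q(t)$ be a smooth solution to \eqref{ILW} on the line or on a circle of any length. Following \cite{KAS}, we evolve solutions of $L\psi=\lambda\psi$ by
\begin{equation}\label{B}
\partial_t\psi=B\psi:=i\psi''+2\lambda\psi'+\omega\psi, \qtq{where} \widehat\omega(\xi)=\frac{2i\xi}{1-e^{-\xi}}\,\widehat q(\xi).
\end{equation}
The function $\omega$ is holomorphic in the strip and is bounded there with all its derivatives. Thus $B$ preserves each $X_\theta$. From the symbol, we see that $\omega$ is purely imaginary on the midline, while on the real axis,
\begin{equation}\label{omega}
\Re\omega=q',\qquad \omega-S\omega=2q',\qquad i\omega'=iq''+Tq''.
\end{equation}

\begin{prop}\label{P:U}
Each element of $V_\bullet$ at time $t'$ extends uniquely to a solution $\psi(t)=U(t,t')\psi(t')$ of \eqref{B} that lies in $V_\bullet$ at all times. For $x,x'\in\R$, the operator
\begin{equation}\label{transfer}
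s_x\,U(t,t')\,Z_\bullet(t')\,s_{x'}
\end{equation}
on $L^2$ is holomorphic in $\lambda$. If $\psi(t)\in V_+(\lambda)$ and $\phi(t)\in V_-(\bar\lambda)$ evolve in this way, then $\W(\phi,\psi)$ is independent of time.
\end{prop}

\begin{proof}
Using \eqref{omega} and \eqref{ILW}, we compute
\[
[B,L]=2q'(D+S-\lambda)+i\omega'-iq''=2q'(L-\lambda)-\partial_tq.
\]
Equivalently,
\begin{equation}\label{triple}
(L-\lambda)(\partial_t-B)=(\partial_t-B+2q')(L-\lambda).
\end{equation}
Near any $(t_0,\lambda_0)$, Theorem~\ref{T:Weyl} provides a basis $\psi_j=Z_\bullet f_j$ of $V_\bullet$ with fixed $f_j\in C_c^\infty$. By Lemma~\ref{L:R} and \eqref{triple}, we have $(\partial_t-B)\psi_j\in V_\bullet$. Its coefficients in this basis are smooth in $t$ and holomorphic in $\lambda$, as one sees by pairing with test functions. Thus \eqref{B} reduces to a linear system of one or two ordinary differential equations with holomorphic dependence on $\lambda$. Covering the time interval by finitely many such neighborhoods proves the first two claims.

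Now let $\psi$ and $\phi$ be two such solutions, with spectral parameters $\lambda$ and $\lambda_1$, and set $F=\phi^*\psi'-(\phi^*)'\psi$. By \eqref{S psi}, for real $y$,
\[
F(y+i)-F(y)=2q'\bar\phi\psi+i(\bar\phi\psi''-\bar\phi''\psi)+(\lambda-\bar\lambda_1)(\bar\phi\psi'-\bar\phi'\psi).
\]
Comparing with \eqref{B} and using $\Re\omega=q'$, we obtain
\begin{equation}\label{micro}
\bigl[\partial_t-(\lambda+\bar\lambda_1)\partial_y\bigr](\bar\phi\psi)(y)=F(y+i)-F(y).
\end{equation}
Take $\lambda_1=\bar\lambda$. As $\Re\omega=0$ on the midline, \eqref{B} also gives
$(\partial_t-2\lambda\partial_x)\bigl[\overline{\phi(z_x)}\psi(z_x)\bigr]=iF'(z_x)$. Therefore
\[
(\partial_t-2\lambda\partial_x)\W_x=\int\pi s_x^2(y)\bigl[F(y+i)-F(y)\bigr]\,dy-2iF'(z_x).
\]
This vanishes by the residue theorem, since $\pi s_x^2(z)=-\frac1\pi(z-z_x)^{-2}+O(1)$ near $z_x$. As $\W_x$ is independent of $x$, it is also independent of $t$.
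\end{proof}

\section{The local Lyapunov exponent}\label{S:4}

For $\lambda\in\HP^\circ$ and nonzero $\psi\in V_+(\lambda)$, we define
\begin{equation}\label{gamma}
M(x)=\int_\R(1+p_x)|\psi|^2\,dy,\qquad \ell=-\tfrac12\log M,\qquad \gamma=\partial_x\ell=\frac{\pi\|\psi\|_x^2}{2M(x)}.
\end{equation}
The integral converges because $1+p_x(y)$ is comparable to $\min\{1,e^{2\pi(y-x)}\}$. Note that $\gamma=\gamma(x;\lambda,q)$ does not depend on the choice of $\psi$. In statements involving time, $q$ is a smooth solution to \eqref{ILW} and $\psi$ evolves by \eqref{B}.

\begin{lemma}\label{L:gamma}
For all $\lambda\in\HP^\circ$, we have
\begin{gather}
|\psi(z_x)|^2=(\gamma-\eta)M,\qquad |\eta|\Lambda^{-2}\lesssim\gamma\le\pi,\label{gamma bounds}\\
\partial_t\ell=2\gamma\Re\lambda-2M^{-1}\Im\bigl[\overline{\psi(z_x)}\psi'(z_x)\bigr],\label{flux}\\
|\partial_x\ell-\pi|\lesssim\sqrt{\pi-\eta},\qquad |\partial_t\ell-2\pi\Re\lambda|\lesssim\Lambda\sqrt{\pi-\eta}.\label{ell bounds}
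\end{gather}
\end{lemma}

\begin{proof}
Lemma~\ref{L:Green} with $\phi=\psi$ and $w=p_x+1$ gives $2\eta M=\W_x(\psi,\psi)$, which is the identity in \eqref{gamma bounds}. The bound $\gamma\le\pi$ follows from $s_x^2\le2(1+p_x)$. The identity shows that $\gamma\ge\eta$, which gives the lower bound when $\eta>0$. When $\eta<0$, it combines with Lemma~\ref{L:mid} to give $|\eta|\le\gamma-\eta\lesssim\Lambda^2\gamma$.

Next, we integrate \eqref{micro} with $\phi=\psi$ against $1+p_x$. By \eqref{residue},
\[
(\partial_t-2\Re\lambda\,\partial_x)M=-2iF(z_x)=4\Im\bigl[\overline{\psi(z_x)}\psi'(z_x)\bigr].
\]
This is \eqref{flux}. Finally, $0\le\pi-\gamma\le\min\{\pi,\pi-\eta\}$, $|\psi(z_x)|^2\le(\pi-\eta)M$, and $|\psi'(z_x)|^2\lesssim\Lambda^2M$. Together these yield \eqref{ell bounds}.
\end{proof}

Our next lemma describes $\ell$ far down the imaginary axis. It is important that $\kappa$ need not be large compared with $q$.

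\begin{lemma}\label{L:large}
Let $\lambda=-i\kappa$, with $\kappa$ larger than an absolute constant. Then
\begin{gather}
|\partial_t\ell-2\kappa\log\kappa|\lesssim\log\kappa+K,\label{large t}\\
\gamma(x)=\Im\zeta(\lambda)-\int k_\kappa(y)q(x+y)\,dy+\tfrac12\partial_x\log(\kappa+\gamma)+O\bigl(\kappa^{-\frac32}K(x)^2\bigr).\label{large x}
\end{gather}
Here $k_\kappa$ is independent of $q$, $|k_\kappa(y)|\lesssim\kappa^{-1}e^{-4|y|}$, and $\kappa\int k_\kappa\to1$ as $\kappa\to\infty$.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta(-i\kappa)$. From $e^{-\zeta}=1-i\kappa-\zeta$ and $0<\Im\zeta<\pi$, we find that
\begin{equation}\label{zeta}
e^{-\zeta}=-i\kappa+O(\log\kappa),\qquad \Re\zeta=-\log\kappa+O(\kappa^{-1}),\qquad \Im\zeta\to\tfrac\pi2.
\end{equation}
By \eqref{gamma bounds}, $\psi$ does not vanish on the midline. Setting $r(x)=\psi'(z_x)/\psi(z_x)-i\zeta$, we may rewrite \eqref{gamma bounds} and \eqref{flux} as
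\begin{equation}\label{via r}
\gamma=\Im\zeta-\Re r+\tfrac12\partial_x\log(\kappa+\gamma),\qquad \partial_t\ell=-2(\kappa+\gamma)(\Re\zeta+\Im r).
\end{equation}
It remains to estimate $r(x)$. By translation, we may take $x=0$.

Let $m=e^{-i\zeta z}\psi$, normalized so that $m(\frac i2)=1$. Then $r(0)=m'(\frac i2)$ and
\[
b(D)m=qm, \qtq{where} b(\xi)=\xi+e^{-\zeta}(e^{-\xi}-1).
\]
By \eqref{gamma bounds} and \eqref{zeta}, $M(0)\le|e^{-\zeta}|/\kappa\lesssim1$. As $\pi-2\le\Im\zeta\le2$, it follows that
\begin{equation}\label{m bound}
\|e^{-2|y|}m\|_{L^2}\lesssim1 \qtq{and so} \|e^{-3|y|}qm\|_{L^1}\lesssim K(0).
\end{equation}

We claim that for $|\Im\xi|\le4$,
\begin{equation}\label{b bound}
|b(\xi)|\gtrsim\tfrac{|\xi|}{\langle\xi\rangle}\bigl[\kappa(1+|e^{-\xi}|)+|\xi|\bigr].
\end{equation}
When $\Re\xi\le3$, this follows from $|e^{-\xi}-1|\gtrsim\frac{|\xi|}{\langle\xi\rangle}(1+|e^{-\xi}|)\gtrsim|\xi|$. When $\Re\xi\ge3$, it follows from $|b(\xi)-\xi-i\kappa|\le\kappa/10$.

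Now consider the kernels
\[
k(y)=\frac1{2\pi}\int\frac{i\xi e^{-\xi/2}}{b(\xi)}\,e^{-i\xi y}\,d\xi,\qquad
g(y',y)=\frac1{2\pi}\int\frac{e^{i\xi y'}-e^{-\xi/2}}{b(\xi)}\,e^{-i\xi y}\,d\xi,
\]
the second being an $L^2$ Fourier transform. The singularities at $\xi=0$ are removable. By \eqref{b bound}, we may integrate along any horizontal line with $|\Im\xi|\le4$. Since $m\in X_{\pi-\Im\zeta}+X_{-\Im\zeta}$, applying Plancherel's theorem to each summand gives
\begin{equation}\label{m rep}
m'(\tfrac i2)=\int k\,qm\,dy \qtq{and} m(y')-1=\int g(y',y)\,(qm)(y)\,dy.
\end{equation}

For $\pm y>0$, we compute $k$ on the line $\Im\xi=\mp4$ and $g$ on the line $\Im\xi=\mp3$. On the latter, $\|1/b\|_{L^2}\lesssim\kappa^{-1/2}$ and $\|e^{-\xi/2}/b\|_{L^1}\lesssim\kappa^{-1}$. This yields
\[
|k(y)|\lesssim\kappa^{-1}e^{-4|y|} \qtq{and} \bigl\|e^{-3|y'|}g(y',y)\bigr\|_{L^2(dy')}\lesssim\kappa^{-\frac12}e^{-3|y|}.
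\]
By \eqref{m bound} and \eqref{m rep}, we deduce that $\|e^{-3|y|}(m-1)\|_{L^2}\lesssim\kappa^{-1/2}K(0)$, and then that
\[
|r(0)|\lesssim\kappa^{-1}K(0) \qtq{and} \Bigl|r(0)-\int kq\,dy\Bigr|\lesssim\kappa^{-\frac32}K(0)^2.
\]
Moreover, $\int k=i/b'(0)=i/(1-e^{-\zeta})=\kappa^{-1}(1+o(1))$. The lemma now follows from \eqref{zeta} and \eqref{via r}, with $k_\kappa=\Re k$.
\end{proof}

The following continuity statement is all the WKB analysis that we need.

\begin{lemma}\label{L:WKB}
If $c\in\R$ and $\|\langle y\rangle^{-1}(q_n-c)\|_{L^2}\to0$, then $\gamma(0;\lambda,q_n)\to\Im\zeta(\lambda+c)$ for each $\lambda\in\HP^\circ$.
\end{lemma}

\begin{proof}
We indicate the potential by a superscript. For $q\equiv c$, the space $V_+$ is spanned by $e^{i\zeta(\lambda+c)z}$, and so $\gamma=\Im\zeta(\lambda+c)$. Choose $f\in C_c^\infty$ with $Z_+^cf\ne0$. For $\theta\in\{0,\pi\}$, the function $e^{\theta y}R_\theta^cf$ is Schwartz. Thus \eqref{R bound} shows that
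\[
R_\theta^{q_n}f-R_\theta^cf=R_\theta^{q_n}(q_n-c)R_\theta^cf\longrightarrow0\quad\text{in $e^{-\theta y}L^2$}.
\]
Hence $Z_+^{q_n}f\to Z_+^cf$ in $L^2((1+p_0)\,dy)$, and the claim follows from \eqref{gamma}.
\end{proof}

Lastly, we connect the Weyl solution with the local density of states. Below, $\partial_\lambda$ denotes the Wirtinger derivative.

\begin{lemma}[Local Thouless formula]\label{L:Thouless}
Given $x<x'$, define $\vartheta(\lambda)=\partial_\lambda\log\bigl(\|\psi\|_x^2/\|\psi\|_{x'}^2\bigr)$ on $\HP^\circ$. Then for $0<\eta<1$,
\[
\biggl|\vartheta(\lambda)-\vartheta(\bar\lambda)+2i\eta\int_x^{x'}\!\!\int\frac{d\mu_y(E)}{|E-\lambda|^2}\,dy\biggr|\lesssim\eta(x'-x)+\frac{\Lambda(x)^2+\Lambda(x')^2}{\eta^2}.
\]
\end{lemma}

\begin{proof}
First let $0<|\eta|<1$. Choose $\psi=Z_+f\ne0$ with $f\in C_c^\infty$ fixed, and let $\dot\psi=\partial_\lambda\psi$, so that $(L-\lambda)\dot\psi=\psi$. With $\phi$ and $\W$ as in Theorem~\ref{T:Weyl}, set
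\[
\alpha(y)=\frac{\W_y(\phi,\dot\psi)}{\W} \qtq{and} d(y;\lambda)=\frac{2\,\overline{\phi(z_y)}\,\psi(z_y)}{i\W}.
\]
Subtracting the instances of \eqref{Green} at $x$ and $x'$ gives
\[
\int(p_x-p_{x'})\,\bar\phi\,\psi=i\W\,[\alpha(x)-\alpha(x')].
\]
As $p_x-p_{x'}=\int_x^{x'}\pi s_y^2\,dy$, the definition \eqref{W} turns this into
\begin{equation}\label{alpha}
\alpha(x)-\alpha(x')=\int_x^{x'}\bigl[d(y;\lambda)-i\bigr]\,dy.
\end{equation}

We claim that
\begin{equation}\label{alpha err}
\bigl|\alpha(y)-\partial_\lambda\log\|\psi\|_y^2\bigr|\lesssim\eta^{-2}\Lambda(y)^2.
\end{equation}
The left-hand side is unchanged if $\psi$ is multiplied by a nonvanishing holomorphic function of $\lambda$. We may therefore take $\psi=Z_+s_yf$, where $f\in C_c^\infty$ is a unit vector with $\|\psi\|_y\ge\frac12\|s_yZ_+s_y\|$ at the given $\lambda$. By \eqref{sing} and \eqref{rank one}, we then have $\|\psi\|_y\gtrsim\Lambda^{-2}$ and $|\W|\ge\|\phi\|_y$. By \eqref{sing}, Lemma~\ref{L:mid}, and Cauchy's estimate on a disc of radius $|\eta|/2$,
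\[
\|\dot\psi\|_y\lesssim\eta^{-2} \qtq{and} |\dot\psi(z_y)|\lesssim\eta^{-2}\Lambda.
\]
Thus each of the two terms in \eqref{alpha err} is $O(\eta^{-2}\Lambda^2)$.

In view of \eqref{alpha} and \eqref{alpha err}, it remains to show that for $0<\eta<1$,
\begin{equation}\label{d jump}
d(y;\lambda)-d(y;\bar\lambda)=-2i\eta\int\frac{d\mu_y(E)}{|E-\lambda|^2}+O(\eta).
\end{equation}
Let $g_n(y')=\sqrt{n/\pi}\,\exp\{-n(y'-\bar z_y)^2\}$. By \eqref{rank one} and a shift of contour, $\langle g_n,Z_+g_n\rangle\to d(y;\lambda)$. Taking Fourier transforms shows that $e^{\theta y'}g_n\to e^{\theta\bar z_y}e_y$ in $\mathcal D^*$ for each real $\theta$. Now
\[
Z_+(\lambda)-Z_+(\bar\lambda)=2i\eta\bigl[R_\pi(\lambda)R_\pi(\bar\lambda)-R_0(\lambda)R_0(\bar\lambda)\bigr].
\]
Testing with $g_n$ and using \eqref{conj}, we see that the left-hand side of \eqref{d jump} equals
\[
-2i\eta\int\frac{d\widetilde\mu_y(E)}{(E+i\pi-\lambda)(E+i\pi-\bar\lambda)}-2i\eta\int\frac{d\mu_y(E)}{|E-\lambda|^2}.
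\]
The first integral is $O(1)$ by Lemma~\ref{L:DOS}.
\end{proof}

\section{The obstacle problem}\label{S:5}

For real $w\in H^1_\loc$ and compactly supported $\chi\in H^1$ on an open subset of $\C$, we write $\langle\Delta w,\chi\rangle=-\int\nabla w\cdot\nabla\chi$. If $w$ is harmonic off $\R$, this depends only on the trace of $\chi$ on $\R$. Indeed, functions with zero trace can be approximated by functions supported away from $\R$. For $\delta>0$, we let
\[
\beta_\delta(r)=\min\{(r-\delta)_+/\delta,\,1\}.
\]
We begin with a version of Kato's inequality.

\begin{lemma}\label{L:Kato}
Let $w\in H^1_\loc$ be real.

\textup{(a)} If $w_+$ or $|w|$ is subharmonic, then $\langle\Delta w,\chi\rangle\ge0$ for every $\chi\ge0$ that vanishes almost everywhere on $\{w\le0\}$.

\textup{(b)} If $\langle\Delta w,\varphi\beta_\delta(w)\rangle\ge0$ for all $\delta>0$ and $0\le\varphi\in C_c^\infty$, then $w_+$ is subharmonic.

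\textup{(c)} If $w\in\CC$, then the measure $w\Delta w$ is non-negative.
\end{lemma}

\begin{proof}
In (a), $\nabla\chi=0$ almost everywhere on $\{w\le0\}$, so $w$ may be replaced by $w_+$ or $|w|$ in the pairing. In (b), the hypothesis gives
\[
-\int\beta_\delta(w)\nabla w\cdot\nabla\varphi\ge\int\varphi\beta_\delta'(w)|\nabla w|^2\ge0,
\]
and we send $\delta\to0$. For (c), applying (a) to $\pm w$ with $\chi=\varphi w_\pm$ shows that $\langle\Delta w,\varphi w\rangle\ge0$. This pairing equals $\int\varphi w\,d(\Delta w)$, because the mollifications of $w$ converge both in $H^1_\loc$ and boundedly at every point.
\end{proof}

The next lemma converts the information provided by the transfer matrix into membership in $\CC$.

\begin{lemma}\label{L:reflect}
Let $w$ be harmonic on $\HP^\circ$ and locally bounded on $\HP$. If $F(\lambda)=\max\{-w(\lambda),w(\bar\lambda)\}$ satisfies $\Delta F\ge0$ on $\Pi$, then $w\in\CC$.
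\end{lemma}

\begin{proof}
On $\Pi$, split $w=w^e+w^o$ into its even and odd parts under $\lambda\mapsto\bar\lambda$. Then $F=|w^e|-w^o$. As $F$ is subharmonic and locally bounded, its even part $|w^e|$ is subharmonic, and both $|w^e|$ and $w^o$ lie in $H^1_\loc(\Pi)$.

Being odd, $\Delta w^o$ annihilates even test functions. It also annihilates odd ones, since they have zero trace. Thus $w^o$ is harmonic on $\Pi$ and vanishes on $\R$. Next, $|\nabla w^e|=|\nabla|w^e||$ almost everywhere, so $w^e$ is locally $H^1$ up to $\R$ from each side. Being even, it lies in $H^1_\loc(\Pi)$.

For $0\le\varphi\in C_c^\infty(\Pi)$, the functions $\varphi\beta_\delta(w)$ and $\varphi\beta_\delta(w^e)$ have the same trace. Hence, by Lemma~\ref{L:Kato}(a),
\[
\langle\Delta w,\varphi\beta_\delta(w)\rangle=\langle\Delta w^e,\varphi\beta_\delta(w^e)\rangle\ge0.
\]
By Lemma~\ref{L:Kato}(b), $w_+$ is subharmonic on $\Pi$, and so on $\HP=\Pi\cup\HP^\circ$. This last step applies equally to $-w$.
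\end{proof}

\begin{prop}\label{P:unique}
For any profile $\Psi$ and any $(t,x)$, the obstacle problem has at most one solution.
\end{prop}

\begin{proof}
Let $\Phi_1$ and $\Phi_2$ be solutions and let $w=\Phi_1-\Phi_2$. We first show that $w_+$ is subharmonic. Fix $\delta>0$ and $0\le\varphi\in C_c^\infty(\HP)$.

As $y\to\infty$, the subharmonic functions $(\Phi_1-\Psi(y))_+$ decrease to zero on $\HP^\circ$. They therefore converge in $L^1_\loc(\HP)$ and, by the sub-mean-value property, locally uniformly on $\HP$. The same holds for $(\Psi(y)-\Phi_2)_+$ as $y\to-\infty$. Thus we may choose $y_0<\dots<y_n$ so that the functions $\Psi_k=\Psi(y_k)$ satisfy
\[
\Psi_0\le\Phi_2+\tfrac\delta4,\qquad \Psi_n\ge\Phi_1-\tfrac\delta4,\qquad 0\le\Psi_{k+1}-\Psi_k\le\tfrac\delta4
\]
on the support of $\varphi$. Define
\[
g_k=\min\bigl\{(\Phi_1-\Psi_k)_+,\,(\Psi_k-\Phi_2)_+\bigr\}\in H^1_\loc\cap L^\infty_\loc.
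\]
At any point of this support where $w>\delta$, the first $k$ with $\Psi_k\ge\Phi_2+\frac\delta4$ has $g_k\ge\frac\delta4$. Consequently,
\[
\varphi\beta_\delta(w)=\sum_k\chi_k, \qtq{where} \chi_k=\frac{\varphi\beta_\delta(w)\,g_k}{\max\{\sum_jg_j,\,\delta/4\}}.
\]
Each $\chi_k$ is a non-negative $H^1$ function that vanishes unless $\Phi_1>\Psi_k>\Phi_2$. By condition (i) and Lemma~\ref{L:Kato}(a),
\[
\langle\Delta w,\chi_k\rangle=\langle\Delta(\Phi_1-\Psi_k),\chi_k\rangle+\langle\Delta(\Psi_k-\Phi_2),\chi_k\rangle\ge0.
\]
Summing in $k$ and using Lemma~\ref{L:Kato}(b), we conclude that $w_+$ is subharmonic.

By (ii) and (iii), $w_+\le C\langle\lambda\rangle\sqrt{\pi-\eta}$ and $w_+(-i\kappa)=o(\kappa)$. For any $\delta>0$, the subharmonic function $w_+-\delta(\pi-\eta)$ is therefore bounded above on the imaginary axis, vanishes on $\partial\HP$, and grows at most like $|\lambda|^{3/2}$. The imaginary axis divides $\HP$ into two quadrants. As $\frac32<2$, the Phragm\'en--Lindel\"of principle shows that this function is bounded above in each of them. By the maximum principle in $\HP$, it is then non-positive. Sending $\delta\to0$ gives $\Phi_1\le\Phi_2$, and equality follows by symmetry.
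\end{proof}

\section{The zero-dispersion and hydrodynamic limits}\label{S:6}

Let $u^\eps(t,x)=q^\eps(t/\eps,x/\eps)$ be solutions to \eqref{ILWe} that are bounded in $L^2(\mathcal M)$, with $\eps\le1$. Implicit constants may now depend on this bound.

We may assume that these solutions are smooth. Indeed, for fixed $\eps$, the measure $\nu^\eps_t$ is a vaguely continuous function of $u^\eps(t)\in L^2$, by Section~\ref{S:2}. By well-posedness, we can thus replace $u^\eps$ with a smooth solution while changing both $u^\eps(t)$ and $\nu_t^\eps$ by at most $\eps$ for $|t|\le1/\eps$. Here the changes are measured in $L^2$ and in a metric for vague convergence, respectively.

Let $K^\eps(t,x)^2=\int e^{-2|y|}|u^\eps(t,x+\eps y)|^2\,dy$; this is $K^2$ evaluated at $(t/\eps,x/\eps)$. By conservation of the $L^2$ norm,
\begin{equation}\label{K}
\int_x^{x+1}K^\eps(t,y)^2\,dy\lesssim1 \qtq{and} K^\eps(t,x)^2\lesssim\eps^{-1}.
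\end{equation}
With $\ell$ the function \eqref{gamma} associated to $q^\eps$, we define
\[
\Phi^\eps(t,x;\lambda)=\eps\bigl[\ell(t/\eps,x/\eps;\lambda)-\ell(0,0;\lambda)\bigr].
\]

\begin{prop}\label{P:compact}
Along a subsequence, $\Phi^\eps$ converges locally uniformly on $\R^2\times\HP^\circ$. Any such limit $\Phi$ satisfies
\begin{equation}\label{entropy}
\Phi(P)-\Phi(Q)\in\CC\quad\text{for all $P,Q\in\R^2$}.
\end{equation}
Moreover, $y\mapsto\Phi(0,y)$ is a profile and $\Phi(t,x)$ solves its obstacle problem at $(t,x)$.
\end{prop}

\begin{proof}
We have $0\le\partial_x\Phi^\eps\le\pi$. Averaging over a spatial interval of length $\delta\le1$ and using \eqref{ell bounds} and \eqref{K}, we obtain
\[
|\Phi^\eps(t,x)-\Phi^\eps(t',x)|\lesssim\delta+\langle\lambda\rangle^{\frac32}\delta^{-\frac12}|t-t'|.
\]
Thus $\Phi^\eps$ is equicontinuous in $(t,x)$, uniformly for bounded $\lambda$. The same argument with $\delta=1$, using \eqref{ell bounds} and \eqref{large t}, gives
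\begin{equation}\label{Phi bounds}
\begin{aligned}
|\Phi^\eps(t,x;\lambda)-\pi(x+2t\Re\lambda)|&\lesssim(1+|t|+|x|)\langle\lambda\rangle\sqrt{\pi-\eta},\\
|\Phi^\eps(t,x;-i\kappa)-2t\kappa\log\kappa|&\lesssim(1+|t|+|x|)\log\kappa.
\end{aligned}
\end{equation}

Fix $P=(t,x)$ and $Q=(t',x')$, and let $w^\eps=\Phi^\eps(P)-\Phi^\eps(Q)$. Let $A_\bullet(P,Q)$ be the operator \eqref{transfer} for the points $P/\eps$ and $Q/\eps$. For a solution of \eqref{B}, write $\|\psi\|_P=\|\psi(t/\eps)\|_{x/\eps}$. We use $\approx$ to denote equality up to an error
\[
O\bigl(\eps\log(2+\tfrac1{\eps|\eta|})\bigr),
\]
uniformly for nonreal $\lambda$ in compact subsets of $\HP$, or of $\Pi$ when $A_-$ or $A$ is involved. By \eqref{K}, we have $\eps\log\Lambda\approx0$.

Let $\psi\in V_+(\lambda)$ and $\phi\in V_-(\bar\lambda)$ be nonzero solutions of \eqref{B}. By \eqref{gamma} and \eqref{gamma bounds},
\[
\eps\log\bigl(\|\psi\|_P/\|\psi\|_Q\bigr)\approx-w^\eps(\lambda).
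\]
As $\W(\phi,\psi)$ is constant in space and time, \eqref{sing} and \eqref{rank one} then give
\[
\eps\log\bigl(\|\phi\|_P/\|\phi\|_Q\bigr)\approx w^\eps(\lambda).
\]
Since $Z_+$ has rank one, $\|A_+(P,Q)\|=\|A_+(Q,Q)\|\,\|\psi\|_P/\|\psi\|_Q$, and similarly for $Z_-$. By \eqref{sing}, it follows that
\begin{equation}\label{A pm}
\eps\log\|A_+(P,Q)\|\approx-w^\eps(\lambda) \qtq{and} \eps\log\|A_-(P,Q)\|\approx w^\eps(\bar\lambda).
\end{equation}
For $\lambda\in\Pi\setminus\R$, we claim that
\begin{equation}\label{A}
\eps\log\|A(P,Q)\|\approx\max\{-w^\eps(\lambda),\,w^\eps(\bar\lambda)\}.
\end{equation}
The upper bound follows from $A=A_++A_-$. For the lower bound, \eqref{sing} shows that any $\psi\in V$ can be written at time $t'/\eps$ as $Zs_{x'/\eps}f$ with $\|f\|_{L^2}\lesssim\Lambda^2\|\psi\|_Q$. Hence $\|A(P,Q)\|\gtrsim\Lambda^{-2}\|\psi\|_P/\|\psi\|_Q$. We apply this to $\psi\in V_\pm(\lambda)$.

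The first relation in \eqref{A pm}, used also with $P$ and $Q$ interchanged, shows that on each closed disc in $\HP^\circ$, the function $w^\eps$ is within $o(1)$ of both a superharmonic and a subharmonic function. It is therefore within $o(1)$ of the Poisson integral of its own boundary values. Taking $Q=(0,0)$ and recalling \eqref{Phi bounds} and the equicontinuity in $(t,x)$, we obtain a subsequence that converges locally uniformly, with a limit $\Phi$ that is harmonic in $\lambda\in\HP^\circ$.

By Proposition~\ref{P:U}, the left-hand side of \eqref{A} is subharmonic on all of $\Pi$. The error in \eqref{A} tends to zero in $L^1_\loc(\Pi)$, and $w^\eps$ is bounded up to the real axis by \eqref{Phi bounds}. Thus $w=\Phi(P)-\Phi(Q)$ satisfies the hypotheses of Lemma~\ref{L:reflect}. This proves \eqref{entropy}.

Finally, \eqref{gamma bounds}, \eqref{K}, and Jensen's inequality give
$\Phi(0,y+1)-\Phi(0,y)\gtrsim|\eta|\langle\lambda\rangle^{-2}$,
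so $\Phi(0,\cdot)$ is a profile. Conditions (i)--(iii) follow from \eqref{entropy} and \eqref{Phi bounds}.
\end{proof}

\begin{prop}\label{P:identify}
Suppose $\Phi^\eps\to\Phi$ as in Proposition~\ref{P:compact}. Then $u^\eps(t)$ converges weakly in $L^2$, uniformly on compact time intervals, and its limit satisfies \eqref{recover}. Moreover, for each $t$, the measures $\nu_t^\eps$ converge vaguely to a measure $\rho(t,x;dE)\,dx$ satisfying
\begin{equation}\label{Thouless}
\Phi(t,x')-\Phi(t,x)=\int_x^{x'}\Gamma[\rho(t,y)]\,dy.
\end{equation}
\end{prop}

\begin{proof}
The linear part of \eqref{ILWe} has symbol $O(\eps\xi^2)$, so $\partial_tu^\eps$ is bounded in $H^{-2}$. By Arzel\`a--Ascoli, $u^\eps$ is precompact for the stated mode of convergence. Let $\bar u$ be a limit point. We integrate \eqref{large x} over $[x/\eps,x'/\eps]$ and multiply by $\eps$. As $0\le\gamma\le\pi$, the total derivative contributes $O(\eps)$. Using \eqref{K} and sending $\eps\to0$, we find that at $\lambda=-i\kappa$,
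\[
\Phi(t,x')-\Phi(t,x)=(x'-x)\Im\zeta-\int k_\kappa\cdot\int_x^{x'}\bar u(t,y)\,dy+O\bigl(\kappa^{-\frac32}\langle x'-x\rangle\bigr).
\]
This proves \eqref{recover}, which in turn determines $\bar u$.

Next, fix $t$ and let $\rho(t,y;dE)\,dy$ be a vague limit point of $\nu_t^\eps$. It suffices to prove \eqref{Thouless}, since taking the Laplacian of this identity determines the limit point.

Let $x<x'$ and $w=\Phi(t,x')-\Phi(t,x)$. As $w\in\CC$ and $w\ge0$, this function is subharmonic on $\HP$. Thus $\pi(x'-x)-w$ is a bounded non-negative superharmonic function, and it vanishes on $\partial\HP$ by \eqref{ell bounds}. By the Riesz decomposition theorem,
\[
w(\lambda)=\pi(x'-x)-\int G(\lambda,E)\,d\sigma(E)
\]
for a measure $\sigma\ge0$ on $\R$ with $\int\langle E\rangle^{-2}d\sigma<\infty$. Differentiating, we find that for $0<\eta<1$ and bounded $\Re\lambda$,
\begin{equation}\label{w jump}
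2(\partial_\lambda w)(\lambda)-2(\partial_\lambda w)(\bar\lambda)=-2i\eta\int\frac{d\sigma(E)}{|E-\lambda|^2}+O(\eta).
\end{equation}

By \eqref{K}, there are points $x_\eps$ and $x_\eps'$ within $\sqrt\eps$ of $x$ and $x'$ at which $(K^\eps)^2\lesssim\eps^{-1/2}$. We apply Lemma~\ref{L:Thouless} on $[x_\eps/\eps,x_\eps'/\eps]$ and multiply by $\eps$. The terms involving $\Lambda$ tend to zero. By \eqref{gamma} and \eqref{gamma bounds}, $\eps\vartheta\to2\partial_\lambda w$ as distributions on $\HP^\circ$. The uniform bound in Lemma~\ref{L:DOS} allows us to pass to the limit in the double integral. We conclude that \eqref{w jump} also holds with $\sigma$ replaced by $\sigma'=\int_x^{x'}\rho(t,y;\cdot)\,dy$.

The Poisson integral of $\sigma-\sigma'$ is therefore $O(\eta)$, locally uniformly in $\Re\lambda$. Sending $\eta\to0$ gives $\sigma=\sigma'$, which is \eqref{Thouless}.
\end{proof}

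\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\Phi$ be a subsequential limit of $\Phi^\eps$. As $u^\eps(0)\to u_0$ and translation is continuous in $L^2$,
\[
\int_{\mathcal M}\int_\R\langle y\rangle^{-2}\,|u^\eps(0,x+\eps y)-u_0(x)|^2\,dy\,dx\longrightarrow0.
\]
Along a further subsequence, the inner integral tends to zero for almost every $x$. For such $x$, Lemma~\ref{L:WKB} gives $\partial_x\Phi^\eps(0,x;\lambda)\to\Im\zeta(\lambda+u_0(x))$. By bounded convergence, $\Phi(0,\cdot)$ is the function $\Psi$ in \eqref{WKB}.

By Propositions~\ref{P:compact} and~\ref{P:unique}, $\Psi$ is a profile and $\Phi(t,x)$ is the unique solution of its obstacle problem. Thus all subsequential limits agree and the whole sequence $\Phi^\eps$ converges. The remaining claims follow from Proposition~\ref{P:identify}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By \eqref{Thouless} at $t=0$, every subsequential limit $\Phi$ satisfies $\Phi(0,y)=\int_0^y\Gamma[\rho(0,x)]\,dx$. Part (a) now follows from Propositions~\ref{P:unique}, \ref{P:compact}, and~\ref{P:identify}, exactly as above.

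We turn to (b). By \eqref{ell bounds} and \eqref{K}, the weak derivatives
\[
\Gamma=\partial_x\Phi \qtq{and} J=-\partial_t\Phi
\]
belong to $L^2_\loc(\R^2\times\HP)$. By \eqref{Thouless}, $\Gamma=\Gamma[\rho(t,x)]$ for almost every $(t,x)$, and so $\Delta\Gamma=2\pi\rho$.

The difference quotients of $\Phi$ in any fixed space-time direction converge in $L^2_\loc(\R^2\times\HP)$. Along a subsequence, they converge in $L^2_\loc(\HP)$ for almost every $(t,x)$. They belong to $\CC$ by \eqref{entropy}. Using rational directions and the fact that $\CC$ is closed, we deduce that for almost every $(t,x)$,
\begin{equation}\label{pencil}
\Gamma\in\CC \qtq{and} J-c\Gamma\in\CC\quad\text{for all $c\in\R$}.
\end{equation}

Let $\bar K$ be a weak limit point of $K^\eps$ in $L^2_\loc(\R^2)$. We pass to weak limits in \eqref{gamma bounds}, \eqref{ell bounds}, and \eqref{large t}, using the convexity of $K\mapsto(\langle\lambda\rangle+K)^{-2}$ for the first. For almost every $(t,x)$, this yields
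\begin{gather*}
|\eta|(\langle\lambda\rangle+\bar K)^{-2}\lesssim\Gamma\le\pi,\qquad
|J+2\pi\Re\lambda|\lesssim(\langle\lambda\rangle+\bar K)\sqrt{\pi-\eta},\\
|J(-i\kappa)+2\kappa\log\kappa|\lesssim\log\kappa+\bar K.
\end{gather*}
These hold first for countable dense sets of $\lambda\in\HP^\circ$ and of large $\kappa$, and then for all such values by continuity. Together with \eqref{pencil}, they show that $y\Gamma$ is a profile and that $-J$ solves its obstacle problem at $(1,0)$. This solution is unique by Proposition~\ref{P:unique}.

Let $j=\frac1{2\pi}\Delta J$. Since $2\pi|j|\le\Delta|J|$, the measure $j\,dx\,dt$ is locally finite. Taking the Laplacian of $\partial_t\Gamma+\partial_xJ=0$ gives
\[
\partial_t\rho+\partial_xj=0.
\]
Fix $(t,x)$ as above. By \eqref{pencil},
\[
-\Delta(J-c\Gamma)_-\le2\pi(j-c\rho)\le\Delta(J-c\Gamma)_+.
\]
As $\Gamma>0$ on $\HP^\circ$, we have $(J-c\Gamma)_\pm\to0$ in $L^1_\loc(\HP)$ as $c\to\pm\infty$. Hence the mass that the non-negative measure $\Delta(J-c\Gamma)_\pm$ gives to any compact set also tends to zero. It follows that $j$ vanishes on bounded $\rho$-null sets. Thus $j=v\rho$ for some $v\in L^1_\loc(\rho)$, which proves \eqref{kinetic} and the first half of \eqref{EOS}.

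Finally, \eqref{pencil} and Lemma~\ref{L:Kato}(c) show that for $\rho$-almost every $E$,
\[
\bigl[J(E)-c\,\Gamma(E)\bigr]\bigl[v(E)-c\bigr]\ge0\quad\text{for all rational $c$}.
\]
Letting $c$ approach $v(E)$ from each side gives $J(E)=v(E)\Gamma(E)$.
\end{proof}

\end{document}
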